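\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem*{introconj*}{Conjecture}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\begin{document}

\begin{abstract}
According to the Buchsbaum--Eisenbud--Horrocks Conjecture, an ideal $I$ of height $c$ should satisfy $\beta_i(R/I)\ge\binom{c}{i}$. We prove these inequalities, for all $i$ and $c$, whenever $R/I$ is graded with a pure resolution. For arbitrary ideals in Noetherian rings we prove a lower bound on $\beta_2(R/I)$ that is superlinear in $c$. It has the conjectured exponent, $c^{2-o(1)}$, when $I$ has $c^{1+o(1)}$ generators.
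\end{abstract}

\title{Individual Betti numbers of cyclic modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the following conjecture, which originates in \cite{BE} and \cite[Problem 24]{Ha}.

\begin{introconj*}[Buchsbaum--Eisenbud--Horrocks]
Suppose $P_\cdot$ is a finite free resolution of a non-zero module $M$ over a commutative Noetherian ring, and let $c$ be the height of the annihilator of $M$. Then $\rank P_i\ge\binom{c}{i}$ for every $i$.
\end{introconj*}

The sum of these inequalities, $\sum_i\rank P_i\ge 2^c$, was proved for large classes of rings by Walker \cite{Wa} and by VandeBogert and Walker \cite{VW}. Much less is known about the individual terms; see the survey \cite{BG}. As far as we know, the existing general bounds are linear in $c$. For example, the Syzygy Theorem \cite{EG} gives $\rank P_2\ge 2c-3$ over rings containing a field. Buchsbaum and Eisenbud \cite{BE} proved the conjecture for $M=R/I$ when the minimal resolution is a commutative, associative dg algebra, but such a structure need not exist \cite{Av}. Erman \cite{Er} proved it for graded modules of small regularity.

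We prove two theorems about cyclic modules. Neither requires finite projective dimension. The first settles the conjecture for cyclic modules with a pure resolution.

\begin{introthm}\label{thmA}
Let $R$ be a standard graded algebra over a field, let $I$ be a proper homogeneous ideal of height $c$, and let $F_\cdot$ be the minimal graded free resolution of $R/I$. Assume $F_i=R(-d_i)^{\beta_i}$ for $0\le i\le c$. Then
$$
\beta_i\ge\binom{c}{i}\qquad\text{for }0\le i\le c.
$$
If equality holds for some $i$ with $0<i<c$, then $I$ is generated by $c$ elements. If $F_\cdot$ has length $c$, then its $i$th differential has rank at least $\binom{c-1}{i-1}$ for $1\le i\le c$.
\end{introthm}

Boocher, Huang and Wolf \cite{BHW} proved the conjecture for Gorenstein algebras of codimension five with a pure resolution. They asked whether there is such an algebra of codimension $15$ with Betti numbers $1,85,630,\dots,2210,2210,\dots,1$. Since $2210<\binom{15}{7}$, Theorem \ref{thmA} shows that there is none.

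The second theorem makes no assumption on the ring or on the shape of the resolution.

\begin{introthm}\label{thmB}
Let $I$ be a proper ideal of height $c$ in a commutative Noetherian ring $R$, and let
$$
\cdots\to R^{b_2}\to R^{b_1}\to R\to R/I\to 0
$$
be a free resolution. Fix a real number $\varepsilon>0$ and an integer $a\ge1$. The following hold once $c$ exceeds a bound depending only on $\varepsilon$ and $a$.
\begin{enumerate}
\item $b_2\ge c^{1.03}$.
\item If $b_1\le c^{1+\varepsilon}$, then $b_2\ge c^{2-7\sqrt{\varepsilon}}$.
\item For some $i\le a\lceil\log_2c\rceil$ we have $b_i>c^{(i+a)/(3+3\log(a+1))}$.
\end{enumerate}
\end{introthm}

Complete intersections show that the exponent $2$ in part (2) is optimal. By part (3), any prescribed power of $c$ is exceeded by one of the first $O(\log c)$ Betti numbers. These results fall short of the full conjecture. They do not apply to non-cyclic modules, and we do not prove $b_2\ge\binom{c}{2}$ for every ideal.

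Both proofs use the multiplication on a resolution of $R/I$, without requiring it to be associative. For Theorem \ref{thmA} it forces $d_{a+b}\le d_a+d_b$, and these inequalities turn the Herzog--K\"uhl formula \cite{HK} into Pascal's recursion. For Theorem \ref{thmB} it lets us build, from small initial Betti numbers, a complex that is small in all degrees and receives a map from a Koszul complex. We then show that no such complex exists.

The numerical inequalities come from pairing complexes with the supernatural bundles of Eisenbud and Schreyer \cite{ES}; see also \cite{EE}. The use of Frobenius to make such bundles available over singular rings follows Ma \cite{Ma} and Iyengar, Ma and Walker \cite{IMW}. Over a polynomial ring, the inequality $d_{a+b}\le d_a+d_b$ was known for $a=1$ \cite{ElS}, and for $a+b=c$ when $R/I$ is Cohen--Macaulay \cite{EHU}. Yang \cite{Ya} has used powers of truncated resolutions to study ideals with linear syzygies.

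\section{Ideals with a pure resolution}

This section contains the proof of Theorem \ref{thmA}. We begin with a cohomological estimate that is needed for both theorems.

Complexes are indexed homologically, and $C_{\le m}$ is the subcomplex of $C$ formed by the terms of degree at most $m$. We write $h^i$ for the dimension of sheaf cohomology over a ground field $k$, and $\HH^i$ for hypercohomology. A bounded complex $\cC$ of coherent sheaves on a projective $k$-scheme satisfies $\dim\HH^{-1}(\cC)\le\sum_lh^{l-1}(\cC_l)$. If $\cC_l=0$ for $l<0$, then applying this to $\cC/\cC_0$ gives
\begin{equation}\label{eq:ker}
\dim\ker\big(H^0(\cC_0)\to\HH^0(\cC)\big)\le\sum_{l\ge1}h^{l-1}(\cC_l).
\end{equation}

Let $n\ge1$, and let $\pi\colon(\PP^1)^n\to\PP^n$ be the map that multiplies binary linear forms. It is finite and flat, and $\pi^*\cO(1)=\cO(1,\dots,1)$.

\begin{defn}\label{def:roots}
Given positive real numbers $z_1,\dots,z_n$, called the \emph{roots}, and an integer $q\ge1$, let $\cE_q$ be the vector bundle $\pi_*\cO(\lfloor qz_1\rfloor,\dots,\lfloor qz_n\rfloor)$ on $\PP^n$. For real $t$, put
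$$
\gamma_i(t)=\prod_{s=1}^n|t+z_s|
$$
if exactly $i$ of the numbers $t+z_s$ are negative, and put $\gamma_i(t)=0$ otherwise.
\end{defn}

\begin{lem}\label{lem:asym}
Let $\cG$ be a coherent sheaf of rank $e$ on $\PP^n$, and fix $T>0$. As $q\to\infty$,
$$
h^i(\cG\otimes\cE_q(t))=e\,q^n\gamma_i(t/q)+O(q^{n-1}),
$$
uniformly for integers $t$ with $|t|\le Tq$.
\end{lem}

\begin{proof}
We may take $k$ infinite. If $\cT$ is a coherent sheaf on $(\PP^1)^n$ with support of dimension $r$, then $h^i(\cT(\mathbf a))=O((1+|\mathbf a|)^r)$ for $\mathbf a\in\Z^n$. This is clear for $r=0$. In general, restrict $\cT$ to a fiber of the $s$th projection that avoids its associated points. By induction on $r$, changing $a_s$ by one changes $h^i(\cT(\mathbf a))$ by $O((1+|\mathbf a|)^{r-1})$, and the claim follows.

By the projection formula, the number to be estimated is $h^i((\pi^*\cG)(\mathbf a))$ with $a_s=\lfloor qz_s\rfloor+t$. For some $\mathbf b\in\Z^n$ there is an injection $\cO(-\mathbf b)^e\to\pi^*\cG$ whose cokernel has support of dimension less than $n$. So this number is $e\,h^i(\cO(\mathbf a-\mathbf b))+O(q^{n-1})$. The K\"unneth formula completes the proof.
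\end{proof}

\begin{prop}\label{prop:graded}
Let $g\colon X\to\PP^n_k$ be finite and surjective, and put $\cO_X(1)=g^*\cO(1)$. Let $\cC$ be a bounded complex in non-negative degrees with $\cC_0=\cO_X$ and $\cC_l=\cO_X(-d_l)^{\beta_l}$. If the inclusion $\cO_X\to\cC$ is zero in the derived category of $X$, then for every choice of roots
$$
\gamma_0(0)\le\sum_{l\ge1}\beta_l\,\gamma_{l-1}(-d_l).
$$
\end{prop}

\begin{proof}
Suppose first that $k$ has characteristic $p>0$, and let $q$ be a power of $p$. Pull $\cC$ back along the $q$th power Frobenius map, and tensor with $g^*\cE_q$. The inclusion of the term of degree zero remains zero in the derived category. With $\cG=g_*\cO_X$, the inequality \eqref{eq:ker} therefore gives
$$
h^0(\cG\otimes\cE_q)\le\sum_{l\ge1}\beta_l\,h^{l-1}(\cG\otimes\cE_q(-qd_l)).
$$
The rank of $\cG$ is positive, so the result follows from Lemma \ref{lem:asym} on letting $q\to\infty$.

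In characteristic zero, choose models of $g$ and $\cC$ over a finitely generated subring $A$ of $k$, with $g_A$ finite and surjective. The inclusion defines a class in $\HH^0(X_A,\cC_A)$, which is $A$-torsion by flat base change. After inverting an element of $A$ the class is zero. The hypotheses then hold on the fiber over any closed point of $\operatorname{Spec}A$, and the first case applies.
\end{proof}

The next lemma explains where the binomial coefficients come from.

\begin{lem}\label{lem:pascal}
Let $0=d_0<d_1<\dots<d_c$ satisfy $d_{a+b}\le d_a+d_b$ whenever $a+b\le c$. Put $\pi_0=1$ and
$$
\pi_i=\prod_{1\le l\le c,\ l\ne i}\frac{d_l}{|d_l-d_i|}\qquad(1\le i\le c).
$$
Then for $1\le i\le c$ we have
$$
\pi_i\ge\binom{c}{i}\qquad\text{and}\qquad\sum_{l<i}(-1)^{i-1-l}\pi_l\ge\binom{c-1}{i-1}.
$$
If $\pi_i=\binom{c}{i}$ for some $0<i<c$, then $d_l=ld_1$ for all $l$.
\end{lem}

\begin{proof}
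For $0\le u\le v\le c$, set
$$
Q_i(u,v)=\prod_{u\le l\le v,\ l\ne i}|d_l-d_i|^{-1}
$$
if $u\le i\le v$, and set $Q_i(u,v)=0$ otherwise. Thus $\pi_i=d_1\cdots d_c\,Q_i(0,c)$. Writing $d_v-d_u=(d_i-d_u)+(d_v-d_i)$, we find for $u<v$ that
\begin{equation}\label{eq:rec}
(d_v-d_u)\,Q_i(u,v)=Q_i(u+1,v)+Q_i(u,v-1).
\end{equation}
We have $Q_i(i,i)=1$ and $d_v-d_u\le d_{v-u}$. Induction on $v-u$ and Pascal's rule now give
$$
d_1\cdots d_{v-u}\,Q_i(u,v)\ge\binom{v-u}{i-u}\qquad(u\le i\le v).
$$
The case $(u,v)=(0,c)$ is the first inequality.

The sum $T(u,v)=\sum_{l<i}(-1)^{i-1-l}Q_l(u,v)$ also satisfies \eqref{eq:rec}. Clearly $T(i,v)=0$ and $T(i-1,i-1)=1$. For $u<i-1$ we have $T(u,i-1)=0$, since up to sign this is a divided difference of a constant function. The same induction gives
$$
d_1\cdots d_{v-u}\,T(u,v)\ge\binom{v-u-1}{i-u-1}\qquad(u<i\le v),
$$
and hence the second inequality.

If $\pi_i=\binom ci$, then every step of the first induction is an equality, so $d_v-d_u=d_{v-u}$ whenever $u\le i\le v$. Assume $0<i<c$. For $i\le l<c$, the pair $(1,l+1)$ gives $d_{l+1}-d_l=d_1$. For $l<i$, comparing the pairs $(l,i)$ and $(l+1,i+1)$ gives $d_{l+1}-d_l=d_{i+1}-d_i=d_1$.
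\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $c\ge2$ and that the ground field $k$ is infinite. Put $n=c-1$. Since $\dim R-\dim R/I\ge c$, a homogeneous system of parameters for $R/I$ cuts out a closed subset of $\Proj R$ that has dimension at least $n$ and misses $V(I)$. Let $X$ be an integral closed subscheme of dimension $n$ in this subset. A linear projection gives a finite surjection $X\to\PP^n$.

Let $\cF$ be the complex of vector bundles on $X$ defined by $F_\cdot$. It is exact, because $F_\cdot$ is locally split exact away from $V(I)$. Hence $\cF_{\le s}$ is quasi-isomorphic to a vector bundle placed in degree $s$. Let $\eta_s\colon\cO_X\to\cF_{\le s}$ be the inclusion, viewed in the derived category.

We claim that $\eta_s\ne0$ for $s\le n$. If $\eta_s=0$, apply Proposition \ref{prop:graded} with all roots equal to $1/2$. The non-zero terms with $l\ge1$ have $d_l\ge1$ and $l-1<n$, so $\gamma_{l-1}(-d_l)=0$. This gives $\gamma_0(0)\le0$, which is false. The claim implies in particular that $F_i\ne0$ for $i\le c$. By minimality, $0=d_0<d_1<\dots<d_c$.

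Next we prove that
\begin{equation}\label{eq:subadd}
d_{a+b}\le d_a+d_b\qquad\text{for }a,b\ge1\text{ with }a+b\le c.
\end{equation}
Since $F_\cdot$ is a resolution, there is a homogeneous chain map $F_\cdot\otimes_RF_\cdot\to F_\cdot$ that is the identity in degree zero. If \eqref{eq:subadd} fails, this map vanishes on $F_a\otimes F_b$ for degree reasons. Then $\eta_{a+b-1}$ factors as
$$
\cO_X\to\cF_{\le a}\otimes\cF_{\le b}\to\cF_{\le a+b-1}.
$$
The second map goes from a sheaf in degree $a+b$ to a sheaf in degree $a+b-1$. It lies in an $\operatorname{Ext}^{-1}$ group, so it is zero. This contradicts the claim.

On the other hand $\eta_c=0$, since it lies in the $c$th cohomology of a sheaf on $X$ and $\dim X<c$. Fix $1\le i\le c$, and apply Proposition \ref{prop:graded} to $\cF_{\le c}$ with roots $d_l$, where $1\le l\le c$ and $l\ne i$. Only the term $l=i$ survives on the right, and we obtain $\beta_i\ge\pi_i$. By \eqref{eq:subadd} and Lemma \ref{lem:pascal}, $\beta_i\ge\binom ci$.

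Suppose $F_\cdot$ has length $c$. Taking Hilbert polynomials in $\cF$ gives the Herzog--K\"uhl equations $\sum_l(-1)^l\beta_ld_l^s=0$ for $0\le s\le n$. Their solution with $\beta_0=1$ is $\beta_l=\pi_l$. The $i$th differential has rank $\sum_{l<i}(-1)^{i-1-l}\beta_l$, so Lemma \ref{lem:pascal} gives the stated bound.

Finally, suppose $\beta_i=\binom ci$ with $0<i<c$. Then $d_l=ld_1$ for $l\le c$. Let $f_1,\dots,f_{\beta_1}$ be minimal generators of $I$, and consider a homogeneous comparison map from their Koszul complex to $F_\cdot$. For $l\le c$, its component $\phi_l\colon\bigwedge^lF_1\to F_l$ is a matrix over $k$. We show by induction that $\phi_l$ is split injective. If $\omega\in\bigwedge^lk^{\beta_1}$ is in the kernel and $l\ge1$, then $\phi_{l-1}(\partial\omega)=0$, so $\partial\omega=0$. The $f_s$ are linearly independent over $k$, so every contraction of $\omega$ vanishes and $\omega=0$. It follows that $\binom{\beta_1}{i}\le\beta_i=\binom ci$, whence $\beta_1\le c$.
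\end{proof}

\section{Ideals in arbitrary Noetherian rings}

We turn to Theorem \ref{thmB}. In the absence of a grading we work on the blow-up of $I$, and filter by order of vanishing along the exceptional divisor.

\begin{defn}
A \emph{pointed complex} over $R$ is a complex $C$ of finitely generated free modules with $C_0=R$ and $C_l=0$ for $l<0$. A \emph{pointed map} is a chain map that is the identity in degree zero.
\end{defn}

We use Hochster's reduction theorem \cite[8.4.1]{BH} in the following form. Suppose a finite system of polynomial equations over $\Z$, in unknowns $X_1,\dots,X_c,Y_1,\dots,Y_r$, has a solution in a local ring containing a field, with the $X_i$ forming a system of parameters. Then it has such a solution in the localization, at a maximal ideal, of an affine domain over a finite field.

\begin{prop}\label{prop:local}
Let $R$ be a local ring of dimension $c\ge2$ containing a field, and let $x=x_1,\dots,x_c$ be a system of parameters. Let $C$ be a pointed complex such that $I=\partial(C_1)$ is integral over $(x)$, and assume there is a pointed map from the Koszul complex $K(x)$ to $C$. Let $1\le m<c$ and $0=z_0<z_1<\dots<z_m=m$, and put
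$$
P(t)=\prod_{i=1}^{m-1}\Big(1+\frac t{z_i}\Big)\prod_{i=m+1}^{c}\Big(1+\frac ti\Big).
$$
Then
$$
\int_0^1P(t)\,dt\le\sum_{l=1}^m\rank(C_l)\int_{z_{l-1}}^{z_l}|P(-t)|\,dt.
$$
\end{prop}

\begin{proof}
Replace $C$ by $C_{\le c}$. The existence of $C$ with the given ranks, of the pointed map, and of equations of integral dependence for the entries of $\partial_1$ is then expressed by a finite system of polynomial equations. So we may assume that $R$ contains a finite field $k$, of characteristic $p$, over which its residue field is finite.

The pointed map shows that $(x)\subseteq I$, so $(x)$ is a reduction of $I$. Let $Y$ be the blow-up of $I$, with exceptional divisor $E$ and $\cO_Y(1)=I\cO_Y=\cO_Y(-E)$. Put $n=c-1$. The $x_i$ generate $\cO_Y(1)$ and define a map $g\colon Y\to\PP^n_k$. Its restriction to $E$ is finite and surjective, so $\cG=g_*\cO_E$ has rank $e>0$.

In Definition \ref{def:roots} take the roots $z_1,\dots,z_{m-1},m+1,\dots,c$, and let $q$ be a power of $p$. The bundles $\cL(t)=g^*\cE_q(t)$ form a decreasing chain, and $\cL(t)/\cL(t+1)$ has the same cohomology as $\cG\otimes\cE_q(t)$. For integers $u\le v$, set
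$$
\cN[u,v]=\cL(uq)/\cL(vq).
$$
This is a sheaf on a thickening of $E$, which is projective over $k$. Summing the estimates of Lemma \ref{lem:asym} gives
\begin{equation}\label{eq:sum}
h^i(\cN[u,v])\le e\,q^c\int_u^v\gamma_i(t)\,dt+O(q^n).
\end{equation}
If $u\ge0$, then $\gamma_i$ vanishes on $[u,v]$ for $i>0$. By additivity of the Euler characteristic, \eqref{eq:sum} is then an equality for $i=0$.

Tensor $\cN[0,c+1]$ with the Koszul complex on the generating sections $x_1^q,\dots,x_c^q$ of $\cO_Y(q)$. The result is an exact complex $\cK$ with
$$
\cK_l=\textstyle\bigwedge^lR^c\otimes_R\cN[-l,\,c+1-l].
$$
For $l>m$, the $(l-1)$th smallest root is $l$, so $\gamma_{l-1}(t)=0$ for $t\ge-l$. Therefore
\begin{equation}\label{eq:small}
\dim\HH^0(\cK_{\le m})=\dim\HH^{-1}(\cK/\cK_{\le m})\le\sum_{l>m}h^{l-1}(\cK_l)=O(q^n).
\end{equation}

Let $C^{(q)}$ be the base change of $C$ along the $q$th power Frobenius map. It receives a pointed map from $K(x^q)$. The inclusions among the $\cL(t)$ induce chain maps
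$$
\cK_{\le m}\to K(x^q)_{\le m}\otimes_R\cN[-m,1]\to C^{(q)}_{\le m}\otimes_R\cN[-m,1].
$$
The first differential of $C^{(q)}$ has entries in $I^q$, and $I^q$ annihilates $\cN[0,1]$. Hence the sheaves $C^{(q)}_l\otimes\cN[0,1]$, for $1\le l\le m$, form a subcomplex of the last complex. Let $\cD$ be the quotient. Thus
$$
\cD_0=\cN[-m,1],\qquad\cD_l=C_l^{(q)}\otimes_R\cN[-m,0]\quad(1\le l\le m).
$$

Consider the maps
$$
H^0(\cN[0,c+1])\xrightarrow{\ \phi\ }H^0(\cD_0)\xrightarrow{\ \psi\ }\HH^0(\cD).
$$
Their composite factors through $\HH^0(\cK_{\le m})$, so it has rank $O(q^n)$ by \eqref{eq:small}. The kernel of $\phi$ is $H^0(\cN[1,c+1])$, so
$$
\rank\phi=e\,q^c\int_0^1\gamma_0(t)\,dt+O(q^n).
$$
By \eqref{eq:ker} and \eqref{eq:sum},
$$
\dim\ker\psi\le e\,q^c\sum_{l=1}^m\rank(C_l)\int_0^m\gamma_{l-1}(-t)\,dt+O(q^n).
$$
On $[0,m]$ the function $\gamma_{l-1}(-t)$ is supported in $[z_{l-1},z_l]$. Now use $\rank\phi\le\rank\psi\phi+\dim\ker\psi$, divide by $eq^c$ and by the product of the roots, and let $q\to\infty$.
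\end{proof}

\begin{prop}\label{prop:growth}
Let $R$ and $C$ be as in Proposition \ref{prop:local}. Let $\lambda\ge1$, let $m$ be a positive integer with $m\le c/(110\lambda)$, and suppose $\rank C_l\le B\lambda^{l-1}$ for $1\le l\le m$. Then
$$
B\ge\lambda^{\theta}\exp(-\theta^2),\qquad\text{where }\theta=m^{1/(4+\log\lambda)}.
$$
\end{prop}

\begin{proof}
Put $\Lambda=4+\log\lambda$, and apply Proposition \ref{prop:local} with $z_i=i\,(i/m)^{1/\Lambda}$. We have $\sum_{i=m+1}^c1/i\ge\log(c/2m)\ge\Lambda$. Comparison with an integral then gives, for $1\le l\le m$,
$$
G_l:=\sum_{i=l}^{m-1}\frac1{z_i}+\sum_{i=m+1}^c\frac1i\ \ge\ \Lambda\,(m/l)^{1/\Lambda}.
$$
In particular $G_l\ge\Lambda$, $G_1\ge\Lambda\theta$, and
$$
z_{l-1}G_l\ge\Lambda(l-1)(1-1/l)^{1/\Lambda}\ge(\Lambda-1)(l-1).
$$

Let $z_{l-1}\le t\le z_l$. Since $l^{l-1}/(l-1)!\le\exp(l-1)$,
$$
|P(-t)|\le\exp(-tG_l)\prod_{i=1}^{l-1}\frac{z_l}{z_i}\le\exp\big(2(l-1)-tG_l\big).
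$$
Integrating, we get
$$
\int_{z_{l-1}}^{z_l}|P(-t)|\,dt\le\frac{\exp(-(\Lambda-3)(l-1))}{\Lambda}=\frac{\exp(1-l)}{\Lambda\,\lambda^{l-1}}.
$$
So the right side of the inequality in Proposition \ref{prop:local} is at most $2B/\Lambda$.

For the left side, use $z_i\ge i/\theta$ and $\log(1+y)\ge y-y^2/2$ for $y\ge0$. These give $\log P(t)\ge\Lambda\theta t-\theta^2$ for $0\le t\le1$. Hence
$$
B\ge\frac\Lambda2\int_0^1P(t)\,dt\ge\exp(-\theta^2)\,\frac{\lambda^\theta\exp(4\theta)-1}{2\theta}\ge\lambda^\theta\exp(-\theta^2).\qedhere
$$
\end{proof}

\begin{cor}\label{cor:exp}
Let $\alpha>0$ and $0<\sigma<1$. Suppose that for arbitrarily large $c$ there are a local ring $(R,\fm)$ of dimension $c$ and a pointed complex $C$ over $R$ such that
\begin{enumerate}
\item $\partial(C_1)$ is $\fm$-primary,
\item there is a pointed map $(C_{\le1})^{\otimes c}\to C$, and
\item $\rank C_l\le2^l\,c^{\alpha+\sigma(l-1)}$ for all $l\ge1$.
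\end{enumerate}
Then
$$
\alpha\ge\sigma\exp\Big(\frac{1-\sigma}{\sigma}\Big)\ge1+\frac{(1-\sigma)^2}{2\sigma}.
$$
\end{cor}

\begin{proof}
Let $p\ge0$ be the characteristic of $R/\fm$, and extend scalars to the ring $R'=R[T]_{\fm R[T]}/(p)$. It contains a field, has infinite residue field, and has dimension $c'\in\{c-1,c\}$. The ideal $\partial(C_1)R'$ therefore has a reduction generated by a system of parameters $x_1,\dots,x_{c'}$. Each $K(x_i)$ has a pointed map to $C_{\le1}\otimes R'$. Tensoring these maps and using (2), we get a pointed map $K(x)\to C\otimes R'$.

Apply Proposition \ref{prop:growth} with $B=2c^\alpha$, $\lambda=2c^\sigma$ and $m=\lfloor c'/(110\lambda)\rfloor$. As $c\to\infty$ we have $\log\theta\to(1-\sigma)/\sigma$. Dividing $\log B\ge\theta\log\lambda-\theta^2$ by $\log c$ gives the first inequality in the limit. The second follows from $\exp(y)\ge1+y+y^2/2$ for $y\ge0$.
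\end{proof}

It remains to construct small complexes. For $b_2$ we use the fact that the Koszul relations on the generators of $I$ are combinations of the minimal syzygies.

\begin{prop}\label{prop:algebra}
Let $(R,\fm,k)$ be a local ring, and let $I$ be a proper ideal with minimal presentation $F_2\to F_1\to I\to0$. Put $\beta_i=\rank F_i$. There is a pointed complex $C$ with $\partial(C_1)=I$ that admits a pointed map $C^{\otimes r}\to C$ for every $r$, and such that, coefficientwise,
$$
\sum_l\rank(C_l)\,s^l\le\frac{1+\beta_1s}{1-\beta_2s^2-\beta_1\beta_2s^3-\beta_1^3s^4}.
$$
\end{prop}

\begin{proof}
Choose a linear map $\mu\colon F_1\otimes F_1\to F_2$ with $\partial\mu(u\otimes v)=\partial(u)v-\partial(v)u$. Let $A$ be the tensor algebra over $R$ on $F_1$ in degree $1$, $F_2$ in degree $2$, and a copy of $F_1\otimes F_1$ in degree $3$. Write $[u|v]$ for the generator of degree $3$ corresponding to $u\otimes v$. Extend the differential of $F_2\to F_1\to R$ to a derivation of $A$ by setting
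$$
\partial[u|v]=uv-\mu(u\otimes v).
$$
The choice of $\mu$ gives $\partial^2=0$, so $A$ is an associative dg algebra. As a complex, $A$ is the direct sum of a minimal complex $C$ and a contractible one. Then $C_0=R$, $\partial(C_1)=I$ and $\rank C_l=\dim H_l(A\otimes k)$. The composite $C^{\otimes r}\to A^{\otimes r}\to A\to C$ is a pointed map.

Let $V$, $U$ and $W$ be the spaces of generators of $A\otimes k$ in degrees $1$, $2$ and $3$. Filter $A\otimes k$ by the number of letters from $U$. The associated graded complex $\bar A$ is the same algebra, with $\partial V=\partial U=0$ and $\partial[u|v]=uv$. We have $\dim H_l(A\otimes k)\le\dim H_l(\bar A)$.

The subcomplex $W\bar A\oplus VV\bar A$ of $\bar A$ is the cone of an isomorphism, so it is exact. Sorting the remaining words by their first letters identifies the quotient complex with
$$
k\oplus V\oplus\big((U\oplus VU\oplus VW)\otimes\bar A\big),
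$$
where the differential acts only on the factor $\bar A$. So $H(s)=\sum_l\dim H_l(\bar A)s^l$ satisfies
$$
H(s)=1+\beta_1s+(\beta_2s^2+\beta_1\beta_2s^3+\beta_1^3s^4)H(s).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
At a minimal prime of $R$ the ideal $I$ becomes the unit ideal, which shows that $b_1\le b_2+1$. Now localize at a minimal prime of $I$ of height $c$. Then $R$ is local of dimension $c$, the ideal $I$ is $\fm$-primary, and the minimal resolution $F_\cdot$ of $R/I$ has ranks $\beta_i\le b_i$.

Let $\alpha\ge1$ and $0<\sigma<1$, and suppose there are examples with $c$ arbitrarily large and
\begin{equation}\label{eq:hyp}
b_1\le c^\alpha,\qquad b_2\le c^{2\sigma},\qquad b_1b_2\le c^{3\sigma},\qquad b_1^3\le c^{4\sigma}.
\end{equation}
Put $\lambda=2c^\sigma$. By induction on $l$, the coefficient of $s^l$ in the inverse of $1-\beta_2s^2-\beta_1\beta_2s^3-\beta_1^3s^4$ is at most $\lambda^l$. For large $c$, the complex of Proposition \ref{prop:algebra} therefore has
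$$
\rank C_l\le(\lambda+b_1)\lambda^{l-1}\le2^lc^{\alpha+\sigma(l-1)}\qquad(l\ge1).
$$
Corollary \ref{cor:exp} then gives
\begin{equation}\label{eq:concl}
\alpha-1\ge(1-\sigma)^2/(2\sigma).
\end{equation}

If (1) fails for arbitrarily large $c$, then \eqref{eq:hyp} holds with $\alpha=1.032$ and $\sigma=0.774$. The right side of \eqref{eq:concl} then exceeds $0.0329$, a contradiction.

For (2) we may assume $\sqrt\varepsilon<1/7$, since otherwise it follows from (1). If (2) fails for arbitrarily large $c$, then \eqref{eq:hyp} holds with $\alpha=1+\varepsilon$ and $\sigma=1-\frac32\sqrt\varepsilon$. Now \eqref{eq:concl} gives $\varepsilon\ge\frac98\varepsilon$, again a contradiction.

For (3), put $h=\lceil\log_2c\rceil$, $j=ah$, $\sigma=1/(1+\log(a+1))$ and $\nu=c^{\sigma/3}$. Suppose that, for arbitrarily large $c$, we have $b_i\le\nu^{i+a}$ for all $i\le j$. Choose a pointed map $\mu\colon F_\cdot\otimes F_\cdot\to F_\cdot$.

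We construct pointed complexes $C^r$ with $C^r_{\le j}=F_{\le j}$, starting from $C^0=F_{\le j}$. The complex $C^r\otimes C^r$ agrees with $F_\cdot\otimes F_\cdot$ in degrees at most $j$. Let $C^{r+1}$ be $F_\cdot$ in degrees at most $j$ and $C^r\otimes C^r$ in degrees above $j$, with differential $\mu\partial$ in degree $j+1$. There is a pointed map $C^r\otimes C^r\to C^{r+1}$, given by $\mu$ in degrees at most $j$ and by the identity above. Since $2^h\ge c$, the complex $C=C^h$ satisfies conditions (1) and (2) of Corollary \ref{cor:exp}.

By construction, $C_l$ is a direct sum of modules $F_{i_0}\otimes\dots\otimes F_{i_N}$. They are indexed by planar binary trees of depth at most $h$ with $N$ internal vertices, whose leaves carry labels $i_0,\dots,i_N\in[0,j]$ with sum $l$, and in which the labels below each internal vertex sum to more than $j$. There are at most $l/j$ internal vertices of each depth, so $N\le l/a$. Each summand thus has rank at most $\nu^{l+a(N+1)}\le\nu^{2l+a}$. The number of summands is at most $(4(j+1))^{l/a+1}$, which is at most $\nu^{l+a}$ for large $c$. Hence $\rank C_l\le\nu^{3l+2a}$.

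Corollary \ref{cor:exp} now applies with $\alpha=(2a+3)\sigma/3$. It gives $(2a+3)/3\ge a+1$, which is false.
\end{proof}

\end{document}
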